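# Anomalous Scaling of the Passive Scalar in a Flow with Finite Correlation Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove anomalous inertial range scaling of the structure functions of a passive scalar advected by a random velocity field that is neither Gaussian nor white in time. The velocity is a sum of eddies of all dyadic sizes, the small ones swept by the large, each living for a fixed small fraction of its turnover time. Its differences scale as $r^\alpha$ with arbitrary $0<\alpha<1$, Kolmogorov's value $1/3$ included, and it is not itself intermittent. The scalar is pumped at scale $L$. In every dimension $d\ge2$, and uniformly in the molecular diffusivity, the second structure function has the Obukhov–Corrsin size, whereas that of each order $p>2$ exceeds its dimensional value by at least a positive power of $L/r$. The proof uses no closed equations for the correlations and no expansion in the roughness.

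---

Obukhov and Corrsin [1] carried Kolmogorov's dimensional reasoning over to a scalar transported by a turbulent flow. They predicted that, in the inertial range, the statistics of scalar differences retain no memory of the pumping scale $L$. Measurements show otherwise [2]. The effect was first derived in Kraichnan's model [3], where the velocity is Gaussian and white in time and the eddy diffusivity at distance $r$ grows as $r^\kappa$. Gawędzki and Kupiainen [4] traced it to zero modes of the operators governing the correlation functions, and found the anomalous exponent $\frac45\kappa+O(\kappa^2)$ for the fourth structure function; see also [5]. Their expansion was later extended to all even orders [6] and to the third power of $\kappa$ [7].

These calculations rest on closed equations, which are lost once the velocity has memory. For such velocities there are formal expansions [8] and a specially designed deterministic example [9]. Armstrong and Zahedi [10] recently proved anomalous scaling, with the exponents to leading order, for steady random flows whose stream matrix has a small Hurst exponent. None of this reaches a random flow with Kolmogorov's scaling in both space and time.

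In this letter we prove anomalous scaling in such a flow, the swept eddy model of [11, 12]. For this model Fefferman and Mayboroda [12] established Richardson dispersion and anomalous dissipation. De Lellis [13] obtained the Obukhov–Corrsin bound at second order, with a loss in the exponent that tends to zero with the Kubo number. We treat all orders above the second. We borrow methods from these papers, as indicated below, but assume none of their results.

The scalar lives on the unit torus $\mathbb T^d$, $d\ge2$, and obeys

$$\partial_tT+(v\cdot\nabla)T-\nu\Delta T=f .\tag{1}$$

The source $f$ is a centered Gaussian field, independent of $v$, with covariance $\delta(t-t')\,\mathcal C(x-x')$. Here $\mathcal C$ is smooth and has zero integral. We put $\epsilon=\frac12\mathcal C(0)>0$ and take for the pumping scale any $L\le1$ such that

$$\mathcal C(0)-\mathcal C(z)\le\epsilon\,|z|^2/L^2 .\tag{2}$$

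To define the velocity, fix $0<\alpha<1$, put $\beta=1-\alpha$, and fix a Kubo number $\theta>0$. The eddies of generation $j=0,1,\dots$ have size, strain rate and lifetime

$$\ell_j=2^{-j},\qquad\lambda_j=\ell_j^{-\beta},\qquad\tau_j=\theta\,2^{-\lceil\beta j\rceil},\tag{3}$$

so that $\theta/2<\lambda_j\tau_j\le\theta$. The integer multiples of $\tau_j$ are the *renewal times* of generation $j$, and the intervals between them are its *windows*. A renewal time of one generation is a renewal time of all finer ones.

At the start of each window the centers $P^j_i$, labeled by $i\in(\mathbb Z/2^j\mathbb Z)^d$, are placed at the points $\ell_j(i+y)$, with one random shift $y$ uniform in $[0,1)^d$. Each center receives a random antisymmetric matrix $\xi^j_i$. During the window,

$$\dot P^j_i=v_{<j}(t,P^j_i),\qquad v_j(t,x)=\ell_j^\alpha\sum_i\xi^j_i\,(\nabla\psi)\Big(\frac{x-P^j_i}{\ell_j}\Big),\tag{4}$$

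where $v_{<j}=\sum_{b<j}v_b$ and $\psi\ne0$ is a radial $C^4$ function supported in the ball of radius $1/8$. The velocity is $v=\sum_jv_j$. It is incompressible.

All shifts and all matrix entries above the diagonal, which we call amplitudes, are independent. The amplitudes have a common law on $[-1,1]$ with mean zero and variance $\sigma^2>0$. We assume that *zero belongs to the support of this law*. This admits the uniform law but excludes the random signs allowed in [12, 13]. The monotonicity condition that those papers impose on the eddy shape will not be needed.

Throughout, constants written $c,C,C_0,C_1$ depend only on $d,\alpha,\psi$ and the law of the amplitudes. In particular they do not depend on $\theta$. For small $\theta$ the eddies of one generation never overlap, and for some $C_0\ge1$,

$$|\nabla^kv_j|\le C\ell_j^{\alpha-k}\ \ (k\le3),\qquad|\nabla v_{<j}|\le C_0\lambda_j,\qquad\sum_{b\ge j}|v_b|\le C_0\ell_j^\alpha .\tag{5}$$

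This follows by induction, as in [12]. If the second bound holds for $j$, distances between the centers of generation $j$ change during a window by a factor at most $e^{C_0\theta}\le2$. The supports therefore stay disjoint, which gives the first bound for $j$.

Thus $v$ is $\alpha$-Hölder with a deterministic constant. Since the generations are orthogonal in mean square, its structure functions of all orders $p\ge2$ have the normal size $r^{p\alpha}$. The eddy diffusivity at distance $r$ is of order $\theta r^\kappa$ with $\kappa=1+\alpha$, and the dissipative scale is $\eta=\nu^{1/\kappa}$, up to a factor depending on $\theta$.

---

For $\nu>0$ the propagator $R(t,s)$ of the unforced equation contracts functions of zero mean exponentially. Hence $T(t)=\int_{-\infty}^tR(t,s)f(s)\,ds$ defines the statistically steady state. Its law is periodic in time with period $\tau_0$, and an overbar will denote the average over a period.

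We write $\langle\cdot\rangle$ for the ensemble average, $\|F\|_p=\langle\int|F|^pdx\rangle^{1/p}$ and $\delta_zT(x)=T(x+z)-T(x)$. The structure functions are

$$S_p(r,t)=\text{the mean of }\ \|\delta_zT(t)\|_p^p\ \text{ over }\ r/2\le|z|\le r .\tag{6}$$

Our result is the following.

*There is $\theta_0>0$ such that for each $0<\theta\le\theta_0$ there are $\mu>0$ and $\Lambda<\infty$, independent of $\nu$, $\mathcal C$, $L$ and $p$, with the following property. Throughout the inertial range $\Lambda\eta\le r\le L/\Lambda$,*

$$\Lambda^{-1}\epsilon\,r^\beta\le\overline{S_2(r)}\le\Lambda\,\epsilon\,r^\beta,\tag{7}$$

*and for every real $p\ge2$,*

$$\overline{S_p(r)^{2/p}}\ \ge\ \Lambda^{-1}\epsilon\,r^\beta\,(L/r)^{\mu(1-2/p)} .\tag{8}$$

*Moreover, each $S_p(r,t)$ is bounded uniformly in $t$ and in small $\nu$.*

By Jensen's inequality, (8) gives

$$\overline{S_p(r)}\ \ge\ (\epsilon/\Lambda)^{p/2}\,(L/r)^{\rho_p}\,r^{(2-\kappa)p/2},\qquad\rho_p=\tfrac12\mu\,(p-2).\tag{9}$$

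This is the anomalous form found in [4], here as a lower bound. The flatness $\overline{S_4}/\overline{S_2}^{\,2}$ is at least $\Lambda^{-4}(L/r)^\mu$. In (8) the time average stands outside the power $2/p$. Comparison with (7) therefore shows that the instantaneous flatness becomes large, so the effect is not produced by the periodic modulation of the statistics.

The upper bound in (7) is an endpoint form of the estimate of [13] and comes from the same method. The new statement is (8). The idea of its proof is that the flow contains, with a fixed probability at each scale, a calm region where a finite band of generations happens to be weak. Little scalar variance can be dissipated there. Calm regions at different scales occur independently, so the dissipation is pushed onto a small set, and this requires large scalar differences.

The last implication underlies the $\beta$-model and has rigorous versions in [14]. That holes at many scales force concentration is familiar from the theory of porous sets and measures [15]. Our task is to produce the holes from Eq. (1).

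---

We shall use two elementary facts. First, for $p\ge2$, $r\le1/4$ and any $z$,

$$\|\delta_zT(t)\|_p\le C\,(1+|z|/r)\,S_p(r,t)^{1/p}.\tag{10}$$

Indeed, if $|z|\le r$, there is a ball of radius $r/4$ of vectors $z'$ such that both $z'$ and $z'-z$ lie in the annulus of (6). Average the inequality $\|\delta_zT\|_p\le\|\delta_{z'}T\|_p+\|\delta_{z'-z}T\|_p$ over this ball. Longer vectors $z$ are cut into pieces.

Second, fix a realization of $v$. Let $w(t,x,y)$ and $\mathcal E(t,x)$ be the averages, over the source alone, of $(T(t,x)-T(t,y))^2$ and of $\nu|\nabla T(t,x)|^2$. Let $H(t,x,y)$ be a kernel that is Lipschitz in time and $C^2$ in space. It may depend on $v$ but not on $f$. Itô's formula and integration by parts give

$$\frac d{dt}\iint wH=\iint w\,\mathcal GH-2\iint\big(\mathcal E(x)+\mathcal E(y)\big)H+2\iint\big(\mathcal C(0)-\mathcal C(x-y)\big)H,\tag{11}$$

where

$$\mathcal G=\partial_t+v(x)\cdot\nabla_x+v(y)\cdot\nabla_y+\nu(\Delta_x+\Delta_y).$$

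We put $e(t)=\langle\int\mathcal E\,dx\rangle$. The balance of scalar variance reads $\overline e=\epsilon$.

---

We begin with the 2-point function. We claim that, for small $\theta$, there are a length $r_0>0$ independent of $\theta$ and a number $\Lambda_2(\theta)$ such that the following holds. For $\Lambda_2\eta\le r\le r_0$ there is an absolutely continuous periodic function $\mathcal N(t)$ with

$$cS_2(r,t)\le\mathcal N(t)\le CS_2(r,t),\qquad\dot{\mathcal N}\ge c\,\theta\,r^{-\beta}S_2(r,t)-C(e+\epsilon).\tag{12}$$

Averaging the differential inequality over a period gives the upper bound in (7):

$$\overline{S_2(r)}\le C\epsilon\,r^\beta/\theta .\tag{13}$$

It also gives $\mathcal N(s)\le\mathcal N(t)+C\int_s^{s+\tau_m}(e+\epsilon)$ for $s\le t\le s+\tau_m$. Averaging over such $t$, and then over the renewal times $s$ of generation $m$ in one period, we obtain

$$\operatorname*{mean}_{s\in\tau_m\mathbb Z}\ S_2(r,s)\le C\epsilon\,\big(r^\beta/\theta+\tau_m\big).\tag{14}$$

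It will be essential that the constant in (14) does not depend on $\theta$.

To prove (12) we insert in (11) a corrected test function of the type introduced in [12] and used in [13]. Regard $x$, $y$ and the centers as independent variables, keep the amplitudes fixed, and put

$$\mathcal B_j=v_j(x)\cdot\nabla_x+v_j(y)\cdot\nabla_y+\sum_{b>j}\sum_iv_j(P^b_i)\cdot\nabla_{P^b_i},\qquad\mathcal B=\sum_j\mathcal B_j .\tag{15}$$

Between renewals, $\mathcal G$ acts on functions of these variables as $\partial_t+\mathcal B+\nu(\Delta_x+\Delta_y)$, where $\partial_t$ now sees only the explicit time dependence. Set $v_{ab}(x)=\mathcal B_av_b(x)$ and $v_{jab}(x)=\mathcal B_jv_{ab}(x)$. The sweeping of small eddies by large ones is expressed by the bounds

$$\begin{aligned}|\nabla v_{ab}|&\le C\lambda_a\lambda_b,&|v_{ab}|&\le C\lambda_a\lambda_b\min(\ell_a,\ell_b),\\|\nabla v_{jab}|&\le C\lambda_j\lambda_a\lambda_b,\qquad&|v_{jab}|&\le C\lambda_j\lambda_a\lambda_b\min(\ell_j,\ell_a,\ell_b).\end{aligned}\tag{16}$$

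To check them, note that near any point of its support $v_b$ is a single eddy $U(X)$, with $X=x-P$, $|X|\le\ell_b/8$ and $|\nabla^kU|\le C\lambda_b\ell_b^{1-k}$ for $k\le3$. We have

$$\mathcal B_aX=v_a(x)-\mathbf 1_{a<b}\,v_a(P),\qquad v_{ab}=\nabla U[\mathcal B_aX].$$

By (5), $\mathcal B_aX$ is bounded by $C\lambda_a\min(\ell_a,\ell_b)$ and its $x$-gradient by $C\lambda_a$. This gives the first line of (16). Next,

$$\mathcal B_j\mathcal B_aX=v_{ja}(x)-\mathbf 1_{a<b}\mathbf 1_{j<b}\,v_{ja}(P),\qquad v_{jab}=\nabla U[\mathcal B_j\mathcal B_aX]+\nabla^2U[\mathcal B_jX,\mathcal B_aX].$$

By the first line, $\mathcal B_j\mathcal B_aX$ is bounded by $C\lambda_j\lambda_a\min(\ell_j,\ell_a,\ell_b)$ and its $x$-gradient by $C\lambda_j\lambda_a$. This gives the second line.

Now let $\phi$ be a function of $z=x-y$ supported in $\ell_n/2\le|z|\le2\ell_n$, with $n\ge3$ and $|\nabla^k\phi|\le\ell_n^{-k}$ for $k\le4$. With $\omega_j=\lambda_j\min(1,\ell_j/\ell_n)$ we have

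$$|\mathcal B_j\phi|\le C\omega_j,\qquad|\mathcal B_j\mathcal B_b\phi|\le C\omega_j\lambda_b,\qquad|\mathcal B_j\mathcal B_a\mathcal B_b\phi|\le C\omega_j\lambda_a\lambda_b .\tag{17}$$

Indeed, each expression is a sum of derivatives of $\phi$ contracted with differences such as $v_{ab}(x)-v_{ab}(y)$. We bound every difference through its gradient, except the one carrying the index $j$. For that one we take the better of the gradient bound and the uniform bound, from (5) or (16).

Let $K=\lceil2\log_2(1/\theta)/\min(\alpha,\beta)\rceil$, and let $J$ be the set of generations $j$ with $|j-n|\le K$. Summing geometric series,

$$\sum_j\omega_j\le C\lambda_n,\qquad\sum_{j\notin J}\omega_j\le C\theta^2\lambda_n .\tag{18}$$

At a renewal time of generation $b$, the average over its fresh shift and amplitudes gives, for $|z|\le1/4$,

$$\big\langle(v_b(x)-v_b(y))^{\otimes2}\big\rangle=\ell_b^{2\alpha}D(z/\ell_b),\qquad D(z)=2\sigma^2\Big[(I\Delta-\nabla\nabla)(\psi*\psi)\Big]_0^z .\tag{19}$$

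The tensor $D$ is isotropic, even, nonnegative and divergence free. It vanishes at the origin and is a constant positive multiple of the identity for $|z|\ge1/4$. The same average of $v_{bb}=\nabla\cdot(v_b\otimes v_b)$ vanishes, because that of $v_b\otimes v_b$ is constant in space. We define

$$\Gamma_b=\tfrac12\tau_b\ell_b^{2\alpha}D(z/\ell_b):\nabla^2\phi,\qquad\mathcal D(z)=\tfrac12\sum_{b\ge0}\tau_b\ell_b^{2\alpha}D(z/\ell_b).$$

The bounds $|D(z)|\le C\min(1,|z|^2)$ and $|\nabla D(z)|\le C|z|$ give $|\Gamma_b|\le C\theta\omega_b$ and $|\mathcal B\Gamma_b|\le C\tau_b\lambda_b^2\lambda_n$.

Let $h_b(t)$ be the time remaining until the next renewal of generation $b$. Let $h_{ab}(t)$ be the integral of $h_b$ from $t$ to the next renewal of the finer of the generations $a,b$. Then $0\le h_b\le\tau_b$ and $0\le h_{ab}\le\tau_a\tau_b$. The corrected test function is

$$H_\phi=\phi+\sum_{b\in J}h_b\,(\mathcal B_b\phi-\Gamma_b)+\sum_{a,b\in J}h_{ab}\,\mathcal B_a\mathcal B_b\phi .\tag{20}$$

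It is supported in the same annulus as $\phi$.

The kernel $H_\phi$ jumps at renewal times, but *its jumps have mean zero given the past*. By the past at time $s$ we mean the data of all windows that began before $s$. The terms of (20) whose finest generation is not renewed at $s$ are continuous there. The others vanish just before $s$.

Just after $s$, the terms $\mathcal B_b\phi$, and $\mathcal B_a\mathcal B_b\phi$ with $a\ne b$, are linear in the fresh amplitudes of their finest generation, and so have mean zero. For $a=b$ we have $h_{bb}=\tau_b^2/2$. By (19) the mean of $h_{bb}\mathcal B_b^2\phi$ is $\tau_b\Gamma_b$, which cancels the term $-h_b\Gamma_b$. Since $w(s)$ is determined by the past, the function $\langle\iint wH_\phi\rangle$ is continuous in time.

Between renewals $\dot h_b=-1$ and $\dot h_{ab}=-h_b$, so that

$$(\partial_t+\mathcal B)H_\phi=\sum_{b\in J}\Gamma_b+\sum_{j\notin J}\mathcal B_j\Big(\phi+\sum_{b\in J}h_b\mathcal B_b\phi\Big)+\mathcal B\Big(\sum_{a,b\in J}h_{ab}\mathcal B_a\mathcal B_b\phi-\sum_{b\in J}h_b\Gamma_b\Big).\tag{21}$$

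We estimate the three terms by (17) and (18). The first differs from $\mathcal D:\nabla^2\phi$ by at most $C\theta^3\lambda_n$. The second is at most $C\theta^2(1+K\theta)\lambda_n$. The third is at most $CK^2\theta^2\lambda_n$.

For the diffusive term, note that all lengths entering (20) are within a factor $2^K$ of $\ell_n$. Hence $|\nu(\Delta_x+\Delta_y)H_\phi|$ is at most a $\theta$-dependent multiple of $\nu\ell_n^{-2}=\lambda_n(\eta/\ell_n)^\kappa$. Therefore, for small $\theta$ and $\ell_n\ge\Lambda_1(\theta)\,\eta$,

$$|H_\phi-\phi|\le CK\theta,\qquad|\mathcal GH_\phi-\mathcal D:\nabla^2\phi|\le CK^2\theta^2\lambda_n .\tag{22}$$

It remains to choose the test function. As in [13, 16], we obtain it from a radial equation. Write $u=|z|$, and let $\mathcal D_L(u)$ be the longitudinal component of $\mathcal D$. For $u\le1$, summation over the generations gives

$$\mathcal D_L\ge c\,\theta u^{2-\beta},\qquad|\mathcal D|\le C\theta u^{2-\beta},\qquad|\mathcal D_L^{(k)}|\le C\theta u^{2-\beta-k}\quad(k\le3).$$

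The lower bound comes from the single generation with $u/2<\ell_b\le u$. Only generations with $\ell_b>4u$ contribute to the derivatives. Put

$$\Pi(u)=u^{-d}\,(u/r)^{\beta/2}\,(1+u/r)^{-4},\qquad g(u)=\theta\int_u^1\frac{s^{1-\beta}\,\Pi(s)}{\mathcal D_L(s)}\,ds .\tag{23}$$

The integrand, with its factor $\theta$, is comparable to $\Pi(s)/s$. For $u\le1/4$ this gives $g\ge c\Pi$ and $|\nabla^kg|\le Cu^{-k}\Pi$ for $0\le k\le4$. Since $\mathcal D$ is isotropic and divergence free,

$$\mathcal D:\nabla^2g=u^{1-d}\big(u^{d-1}\mathcal D_L\,g'\big)'=-\theta u^{1-d}\big(u^{d-\beta}\Pi\big)'\ge\tfrac12\beta\,\theta\,u^{-\beta}\Pi .\tag{24}$$

Use a smooth dyadic partition of unity to split $g$ into pieces $\phi_n$ supported in $\ell_n/2\le u\le2\ell_n$. Let $H=\sum_{n=3}^{n_1}H_{\phi_n}$, where $\Lambda_1\eta\le\ell_{n_1}<2\Lambda_1\eta$. As $K^2\theta\to0$ with $\theta$, the estimates (22) and (24) show that, for small $\theta$,

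$$H\ge c\Pi,\qquad\mathcal GH\ge c\,\theta\,u^{-\beta}\Pi\qquad\text{for }\ \ell_{n_1}\le u\le1/8 .$$

Everywhere we have $|H|\le C\Pi$ and $|\mathcal GH|\le C\theta u^{-\beta}\Pi$. Outside the range just displayed, $H$ lives only on the two edge annuli $\ell_{n_1}/2\le u\le\ell_{n_1}$ and $1/8\le u\le1/4$. The integrals of $\Pi$ over these are at most $C(\ell_{n_1}/r)^{\beta/2}$ and $Cr^3$ respectively.

Set $\mathcal N=\langle\iint wH\rangle$, and let $2\ell_{n_1}\le r\le1/8$. Since $\int\Pi\,(1+u/r)^2dz\le C$, inequality (10) gives $\mathcal N\le CS_2(r,t)$. Keeping only the annulus $r/2\le u\le r$ and the two edges, we also get

$$\mathcal N\ge\big[c-C(\ell_{n_1}/r)^{\beta/2}-Cr\big]S_2(r,t).$$

We treat $\mathcal GH$ in the same way, except that on the inner edge we use $\|\delta_zT\|_2^2\le|z|^2e/\nu$. This yields

$$\Big\langle\iint w\,\mathcal GH\Big\rangle\ge\theta\,(cr^{-\beta}-Cr)\,S_2(r,t)-C\theta\,(\ell_{n_1}/r)^{\beta/2}\,(2\Lambda_1)^\kappa\,e .$$

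The last two terms of (11) have mean at most $C(e+\epsilon)$ in modulus, because $\int\Pi\,dz\le C$ and $0\le\mathcal C(0)-\mathcal C(z)\le4\epsilon$. Taking $r_0$ small and $\Lambda_2(\theta)$ large, we obtain (12).

The uniform bound on the structure functions follows at once. The proof of (12) applies, with $\epsilon=0$, to an unforced solution $T$ with deterministic initial data of zero mean. Take $r=r_0$. By (10), $S_2(r_0,t)$ is comparable to $\|T\|_2^2$, and $e=-\frac12\frac d{dt}\|T\|_2^2$. So $C\|T\|_2^2-\mathcal N$, with $C$ large, is comparable to $\|T\|_2^2$ and decays exponentially at a rate independent of $\nu$. By the maximum principle and interpolation, every norm $\|T\|_p$ decays exponentially too.

Now write $\mathcal C(x-y)=\sum_ib_i(x)b_i(y)$ with multiples $b_i$ of sines and cosines, so that $\sum_i\|b_i\|_\infty^2=4\epsilon$. Given $v$, the steady state is Gaussian with variance $\sum_i\int_{-\infty}^t(R(t,s)b_i)^2ds$. By Minkowski's inequality, $\|T(t)\|_p^2$ is therefore at most $\epsilon$ times a constant independent of $\nu$ and $t$.

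---

We turn to the higher structure functions. The link between scalar differences and dissipation is a local balance, which we again draw from (11). For $r\le1/4$ put

$$\chi_r(x)=r^{-d}\Big(1+r^{-2}\sum_{i=1}^d\sin^2\pi x_i\Big)^{-d-1},$$

$$W_r(s,x_0)=\iint w(s,x,y)\,\chi_r(x-x_0)\,\chi_r(y-x_0)\,dx\,dy .$$

Let $\gamma$ be a Lipschitz path on $[s,s+\tau]$, possibly depending on $v$. Suppose that on this interval

$$\tau\,|v(t,x)-\dot\gamma(t)|\le r+|x-\gamma(t)|\quad\text{for all }x,\qquad\nu\tau\le r^2 .\tag{25}$$

Then

$$\int_s^{s+\tau}dt\int_{|x-\gamma(t)|\le5\sqrt d\,r}\mathcal E\,dx\ \le\ Cr^d\big[W_r(s,\gamma(s))+\epsilon\,\tau\,r^2/L^2\big].\tag{26}$$

To see this, take

$$H=e^{-C(t-s)/\tau}\,\chi_r(x-\gamma(t))\,\chi_r(y-\gamma(t)).$$

We have $|\nabla\chi_r|\le C\chi_r/(r+|x|)$ and $|\Delta\chi_r|\le C\chi_r/r^2$. Hence (25) gives $\mathcal GH\le0$ if the constant in the exponent is large enough. Integrate (11) over $[s,s+\tau]$, drop the nonnegative value of $\iint wH$ at the final time, and bound the source term by (2). Since $\int\chi_r\ge c$, and $\chi_r\ge cr^{-d}$ on the ball in (26), the claim follows.

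Because $\int\chi_r\,(1+|x|/r)^2dx\le C$, Minkowski's inequality and (10) also give

$$\|W_r(s,\cdot)\|_{p/2}\le C\,S_p(r,s)^{2/p}\qquad(p\ge2).\tag{27}$$

By (10) it suffices to prove (8) for $r=\ell_N$. We coarse-grain the dissipation at this scale. Let $\gamma_{s,x}$ be the trajectory of $v_{<N}$ through the point $(s,x)$, and define

$$\mathcal E_N(s,x)=\text{the mean of }\ \mathcal E(t,y)\ \text{ over }\ s\le t\le s+\tau_N,\ \ |y-\gamma_{s,x}(t)|\le\ell_N .\tag{28}$$

The flow of $v_{<N}$ preserves volume, so $\overline{\langle\int\mathcal E_N\,dx\rangle}=\epsilon$. By (5), condition (25) holds for these trajectories with $r=\ell_N$ and $\tau=\tau_N$, provided $C_0\theta\le1$ and $\ell_N\ge\eta$. Hence

$$\mathcal E_N(s,x)\le C\tau_N^{-1}\,W_{\ell_N}(s,x)+C\epsilon\,\ell_N^2/L^2 .\tag{29}$$

We shall show that a third of $\mathcal E_N$ is carried by a small set.

---

The calm regions depend on a power of two $M$, on integers $k>k_0\ge1$, and on a threshold $\xi_*>0$. We will choose $M$ first, then $\theta_0$, then $k_0$, and finally $k$ and $\xi_*$. We require from the outset that $2C_0(M+1)\theta\le1$.

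Let $m_0\ge4$ be the least integer with $\ell_{m_0}\le\min(L,r_0)$ and $M\tau_{m_0}\le\tau_0$. For a generation $m$ with $m_0\le m\le N-k$, put

$$\ell=\ell_{m+k_0},\qquad\tau=(M+1)\tau_m .$$

Over times up to $\tau$, the flow of $v_{<m}$ changes distances by a factor at most $e^{1/2}$. We take $\ell_N/\eta$ so large that $\ell\ge\Lambda_2\eta$ and $\nu\tau\le\ell^2$. This is possible uniformly in $m$, since $\ell\ge\ell_N$ and $\tau\le2^{\beta k_0}\ell^\beta$.

Group the windows of generation $m$ into runs of $M$ consecutive windows. There are $M$ ways to do so. We pick the one for which the mean of $S_2(\ell,s)$ over the starting times $s$ of the runs is least. This mean obeys the bound (14).

Cut the torus into cubes $Q$ of side $\ell$. For a run starting at time $s$, let the flow of $v_{<m}$ carry $Q$ from time $s$ to the end of the run. We call the space-time region so swept a *tube*. The tubes partition space-time and are determined by the generations below $m$. Let $\gamma$ be the trajectory of the center of $Q$, continued over $[s,s+\tau]$.

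Consider all generations $m\le j<m+k$ and all their windows inside $[s,s+\tau]$. For such a window, starting at time $t'$, select the labels $i$ that differ from the integer part of $\gamma(t')/\ell_j$ by at most $4\cdot2^{j-m}$ in each coordinate. Call the tube *calm* if all amplitudes with selected labels are at most $\xi_*$ in modulus.

The selection depends only on the generations below $m$. The number of selected amplitudes is deterministic and bounded uniformly in $m$, and zero is in the support of their law. So, given the generations below $m$ and the past at time $s$, the tube is calm with a deterministic probability

$$q_m\ge q>0,$$

where $q$ does not depend on $m$.

Every eddy of the generations $m\le j<m+k$ that meets the ball $|x-\gamma(t)|\le\ell_m$ during $[s,s+\tau]$ is selected. Indeed, its center $P$ satisfies

$$|\dot P-\dot\gamma|\le C_0\lambda_m\big(|P-\gamma|+\ell_m\big)$$

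by (5), and is within $\frac98\ell_m$ of $\gamma$ at some time of its window. By Gronwall's inequality it was within $3\ell_m$ of $\gamma$ when the window began.

Hence, for a calm tube,

$$|v-v_{<m}|\le\big(C\xi_*+C_02^{-\alpha k}\big)\,\ell_m^\alpha$$

on that ball. Outside the ball, $|v-v_{<m}|\le C_0\lambda_m|x-\gamma|$. Given $k_0$, we choose $k$ and $\xi_*$ so that, for all $m$,

$$\big(C\xi_*+C_02^{-\alpha k}\big)\,\ell_m^\alpha\,\tau\le\ell,\qquad C_0\,\ell_m^\alpha\,\tau_{m+k}\le\ell .\tag{30}$$

Since $2C_0\lambda_m\tau\le1$, the first inequality shows that the path $\gamma$ of a calm tube satisfies (25) with $r=\ell$.

The second inequality controls the coarse-graining. A point $(s',x)$ of the tube is within $\sqrt d\,\ell$ of $\gamma(s')$. During the following time $\tau_N\le\tau_{m+k}$, the trajectory $\gamma_{s',x}$ stays within $2(\sqrt d+1)\ell$ of $\gamma$. Therefore the region over which (28) averages lies in the region of integration of (26), with $r=\ell$. The averaging (28) preserves volume, so for a calm tube

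$$\int_{\rm tube}\mathcal E_N\ \le\ C\ell^d\big[W_\ell(s,\gamma(s))+\epsilon\,\tau\,\ell^2/L^2\big].\tag{31}$$

The right side of (31) is determined by the past at time $s$, so it is *independent of the event that the tube is calm*. Multiplying (31) by the indicator of that event and averaging thus produces exactly the factor $q_m$.

Next we sum over the cubes $Q$. The function $W_\ell(s,\cdot)$ varies by at most a constant factor on each cube. By (27), the mean of $\sum_Q\ell^dW_\ell(s,\gamma(s))$ is then at most $CS_2(\ell,s)$.

Finally we divide by the duration $M\tau_m$ of a run, average over the runs, and apply (14). Let $\mathbf 1_m(t,x)$ indicate that the tube through $(t,x)$ is calm. Using $\ell^\beta/\tau_m\le2^{1-\beta k_0}/\theta$ and $\ell\le2^{-k_0}L$, we arrive at

$$\overline{\Big\langle\int\mathcal E_N\,\mathbf 1_m\,dx\Big\rangle}\ \le\ C_1\,q_m\,\epsilon\,\Big[\frac1M+\frac{2^{1-\beta k_0}}{\theta^2}+4^{-k_0}\Big].\tag{32}$$

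The constant $C_1$ comes from (14), (26) and (27). It does not depend on $\theta$, $M$, $k_0$, $k$ or $\xi_*$.

We can now fix the parameters. Take $M\ge6C_1$. Take $\theta_0$ so small that the preceding estimates hold and $2C_0(M+1)\theta_0\le1$. For $\theta\le\theta_0$, take $k_0$ so large that each of the last two terms in the bracket is at most $1/(6C_1)$. Then choose $k$ and $\xi_*$ by (30). The result is

$$\overline{\Big\langle\int\mathcal E_N\,\mathbf 1_m\,dx\Big\rangle}\ \le\ \tfrac12\,q_m\,\epsilon .\tag{33}$$

Calm tubes occupy a fraction $q_m$ of space-time but receive at most half of their share of the dissipation.

We apply this for $m=m_0,\ m_0+k,\ m_0+2k,\dots$, as long as $m\le N-k$. Fix a point $(t,x)$. The variable $\mathbf 1_m(t,x)$ is determined by the generations below $m+k$. Given those below $m$, it equals one with the deterministic probability $q_m$. Along our sequence these variables are therefore independent.

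Let $\Sigma=\sum_mq_m$, so that $\Sigma\ge q\lfloor(N-m_0)/k\rfloor$. Let $G$ be the random set of points $(t,x)$ where $\sum_m\mathbf 1_m\le\frac34\Sigma$. Since $\ell_{m_0}\ge cL$, Chernoff's bound gives, for every $(t,x)$,

$$\langle\mathbf 1_G(t,x)\rangle\le e^{-\Sigma/32}\le C\,(\ell_N/L)^\mu,\qquad\mu=\frac q{32\,k\ln2}.\tag{34}$$

On the other hand, by (33) and Markov's inequality, the complement of $G$ carries a mean dissipation of at most

$$\frac4{3\Sigma}\cdot\frac12\,\Sigma\,\epsilon=\frac23\,\epsilon .$$

At least a third of the coarse-grained dissipation thus sits on $G$, whose mean volume vanishes as a power of $\ell_N/L$.

We insert (29) and apply Hölder's inequality at each fixed time, with (27) and (34):

$$\frac\epsilon3\le\overline{\Big\langle\int\mathcal E_N\,\mathbf 1_G\,dx\Big\rangle}\le\frac C{\tau_N}\Big(\frac{\ell_N}L\Big)^{\mu(1-2/p)}\ \overline{S_p(\ell_N)^{2/p}}+C\epsilon\,\frac{\ell_N^2}{L^2}.$$

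For $\ell_N\le L/\Lambda$ with $\Lambda$ large, the last term is at most $\epsilon/6$. As $\tau_N>\frac12\theta\ell_N^\beta$, this is (8). The case $p=2$ is the lower bound in (7), and the proof is complete.

---

The argument bounds the anomalous exponents from below but does not compute them. Our $\mu$ is proportional to the probability of a rare event, and is surely far below the true value. It tends to zero with $\theta$, so we do not recover the explicit exponents of [4, 6] in the white noise limit. The Kubo number has to be small, although it stays fixed as $\nu\to0$ and the number of scales grows.

In return, the roughness of the flow is arbitrary, and the derivation of (8) from (14) used neither isotropy nor the vanishing mean of the amplitudes. It needed the independence of the generations, the bounds (5), and a chance for finitely many eddies to be weak. In this model, normal scaling at second order is itself what forces anomalous scaling at all higher orders. The same reasoning may apply to other flows in which no zero modes are available.

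**References**

[1] A. M. Obukhov, Izv. Akad. Nauk SSSR, Ser. Geogr. Geofiz. **13**, 58 (1949); S. Corrsin, J. Appl. Phys. **22**, 469 (1951).

[2] Z. Warhaft, Annu. Rev. Fluid Mech. **32**, 203 (2000).

[3] R. H. Kraichnan, Phys. Fluids **11**, 945 (1968); Phys. Rev. Lett. **72**, 1016 (1994).

[4] K. Gawędzki and A. Kupiainen, Phys. Rev. Lett. **75**, 3834 (1995).

[5] M. Chertkov, G. Falkovich, I. Kolokolov and V. Lebedev, Phys. Rev. E **52**, 4924 (1995); B. Shraiman and E. Siggia, C. R. Acad. Sci. Paris **321**, 279 (1995).

[6] D. Bernard, K. Gawędzki and A. Kupiainen, Phys. Rev. E **54**, 2564 (1996).

[7] L. Ts. Adzhemyan, N. V. Antonov, V. A. Barinov, Yu. S. Kabrits and A. N. Vasil'ev, Phys. Rev. E **64**, 056306 (2001).

[8] M. Chertkov, G. Falkovich and V. Lebedev, Phys. Rev. Lett. **76**, 3707 (1996); N. V. Antonov, Phys. Rev. E **60**, 6691 (1999).

[9] E. Hess-Childs and K. Rowan, arXiv:2508.00115.

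[10] S. Armstrong and S. Zahedi, arXiv:2612.50939.

[11] R. Jimenez, S. Mayboroda, C. De Lellis, D. N. Spergel and M. Engelstein, arXiv:2611.07121.

[12] C. Fefferman and S. Mayboroda, arXiv:2611.07694.

[13] C. De Lellis, arXiv:2611.07076.

[14] U. Frisch, P.-L. Sulem and M. Nelkin, J. Fluid Mech. **87**, 719 (1978); G. L. Eyink, arXiv:chao-dyn/9603007; L. De Rosa and P. Isett, arXiv:2212.08176; L. De Rosa, T. D. Drivas, M. Inversi and P. Isett, arXiv:2502.10032.

[15] P. Koskela and S. Rohde, Math. Ann. **309**, 593 (1997); P. Shmerkin, arXiv:1010.1394.

[16] T. D. Drivas, L. Galeati and U. Pappalettera, arXiv:2509.10211.
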